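\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,dsfont}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\operatorname{\mathbb E}}
\renewcommand{\P}{\operatorname{\mathbb P}}
\newcommand{\F}{\mathbb F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\indi}{\mathds 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\agr}{\mathrm{agr}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{\Large\bf Estimation in the stochastic block model:\\ Belief propagation is not optimal in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When a low-rank estimation problem undergoes a first-order phase transition, message passing stops at a poor fixed point, and every polynomial-time algorithm is expected to do the same. For the sparse stochastic block model this prediction goes back to Decelle, Krzakala, Moore and Zdeborov\'a. We show that it is false for general affinity matrices. For every $\epsilon>0$ we construct an ordinary undirected block model, with finitely many equally likely communities of equal expected degree, in which belief propagation and all local algorithms label at most an $\epsilon$ fraction of the vertices correctly, and polynomials of linear degree reduce the trivial error by at most an $\epsilon$ fraction. Yet a polynomial-time algorithm labels a $1-\epsilon$ fraction correctly. It extracts an error-free system of linear equations from the unlabelled graph. The affinity matrix has zero entries. When these are made slightly positive, both lower bounds persist unchanged, and the algorithm runs in time $e^{\gamma n}$ with $\gamma$ arbitrarily small.
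\end{abstract}

\section{Introduction}

The limits of low-rank matrix estimation are described by a replica-symmetric potential. Its global maximizer gives the error of the posterior mean; for the spiked Wigner model, El Alaoui and Krzakala~\cite{EK} give a short proof. Message passing reaches only the first local maximizer. The parameters for which the two differ form the \emph{hard phase}, and a central belief in the subject, recalled in~\cite{EK}, is that no efficient algorithm does better than message passing there.

We examine this belief in the sparse version of the problem, the \emph{stochastic block model}. Fix $q\ge2$ and a symmetric $q\times q$ matrix $C$ with nonnegative entries. The labels $\sigma_1,\dots,\sigma_n$ are i.i.d.\ uniform on $[q]$. Given the labels, one observes a graph $G$ whose edges are independent, with adjacency matrix $A$ satisfying
\begin{equation}\label{model}
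\P(A_{uv}=1\mid\sigma)=1-e^{-C_{\sigma_u\sigma_v}/n}=\frac{C_{\sigma_u\sigma_v}}{n}+O(n^{-2}).
\end{equation}
Equivalently, $A$ records the negative entries of $W_{uv}-C_{\sigma_u\sigma_v}/n$, a finite-rank deformation of a Wigner matrix with exponential entries. The matrix $C$ is known and does not depend on $n$. The quality of an estimator is its agreement
\[
\agr(\widehat\sigma):=\max_{\pi\in S_q}\frac1n\,\big|\{v:\ \pi(\widehat\sigma_v)=\sigma_v\}\big| .
\]

Decelle, Krzakala, Moore and Zdeborov\'a~\cite{DKMZ} analyzed this model for general $C$, including matrices with zero entries such as planted coloring. They predicted that belief propagation (BP) is optimal among efficient algorithms. The standard way to make the performance of BP precise is as follows~\cite{KMS}. Reveal each label independently with a small probability $\alpha$, to break symmetries. Call an estimator \emph{$(t,\alpha)$-local} if it computes $\widehat\sigma_v$ by a fixed, possibly randomized, rule from the ball of radius $t$ around $v$ and the labels revealed in it. As $n\to\infty$, the best such estimator is given by $t$ rounds of BP.

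A second benchmark is the class of low-degree polynomials in $A$~\cite{HS,SchW}. These are asked to predict $\Theta:=\indi\{\sigma_1=\sigma_2\}$, for which the zero polynomial has mean squared error $1/q$.

Our main result is that both benchmarks can be as wrong as possible. Here ``w.h.p.''\ means with probability tending to one as $n\to\infty$.

\begin{theorem}\label{main}
For every $\epsilon\in(0,1)$ there are $q$, a matrix $C$ with constant row sums, and constants $\alpha,c>0$ such that the following hold in the model~\eqref{model}.
\begin{enumerate}
\item[(a)] A polynomial-time algorithm, given only $G$, returns $\widehat\sigma$ with $\agr(\widehat\sigma)\ge1-\epsilon$ w.h.p. It also predicts $\Theta$ with mean squared error at most $\epsilon/q$ for large $n$.
\item[(b)] For every $t$, every $(t,\alpha)$-local estimator has $\agr(\widehat\sigma)\le\epsilon$ w.h.p.
\item[(c)] For large $n$, every polynomial $f$ of degree at most $cn$ satisfies $\E(f(A)-\Theta)^2\ge(1-\epsilon)/q$.
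\end{enumerate}
\end{theorem}

Part (b) says that BP stays stuck even when a positive fraction of the labels is handed to it, and part (a) implies that the labels are statistically recoverable. So the model lies in the hard phase, and it is easy. Part of this phenomenon survives when all affinities are positive.

\begin{theorem}\label{noisy}
With $C$ as in Theorem~\ref{main}, add $\nu>0$ to every entry. For all small $\nu$, statements (b) and (c) hold with the same $\alpha$ and $c$, and the guarantees in (a) are achieved in time $e^{\gamma(\nu)n}$, where $\gamma(\nu)\to0$ as $\nu\to0$.
\end{theorem}

Thus, even among strictly positive models, neither the stability of the BP fixed point nor the degree at which polynomials succeed determines the exponent of the running time up to a constant factor.

\section{Comment on earlier work}

The evidence for the optimality of message passing is substantial. With two symmetric communities, BP attains the Bayes error~\cite{MNS,YP}. Low-degree polynomials fail below the Kesten--Stigum threshold~\cite{HS,SoW}. In the spiked Wigner model they cannot beat approximate message passing at constant degree~\cite{MW}, at degree $o(n^{1/60})$~\cite{Li}, or, under a stability condition, at degree $o(n)$~\cite{FJSW}. Low-degree bounds have also been tied to the Franz--Parisi potential~\cite{BEHSWZ,TWZ}.

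Exceptions are known in other models. Gaussian elimination solves planted XOR-SAT in its hard phase (see~\cite{ZK}), and lattice reduction solves some noiseless Gaussian problems~\cite{DK,ZSWB}. Algebraic decoding gives counterexamples to general forms of the low-degree conjecture~\cite{HW,BHJK}. Noiseless random lifts of a graph, whose edges are not independent, are betrayed by their exact eigenvalues (see~\cite{KY}). In all these examples the input displays the equations to be solved. Within the block model, the Kesten--Stigum threshold can be beaten when the number of communities exceeds $\sqrt n$~\cite{CMSW}. We know of no earlier example with a fixed matrix $C$ in which an efficient algorithm beats BP.

There is a reason not to expect one. The edges of $G$ carry no labels, so they do not say which equation they stand for. The only exact information is that $\sigma$ is a homomorphism from $G$ to the support of $C$, and homomorphism problems for undirected graphs are either trivial or NP-complete~\cite{HN}. Statistical methods can guess the missing names, but they err on a constant fraction of the vertices, and that defeats Gaussian elimination.

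We get around this by giving each vertex a \emph{role} and a \emph{value}. Roles are estimated spectrally. Zero entries of $C$ then allow us to certify the roles of most vertices with no error at all. Once roles are certified, the edges become linear equations in the values, and these equations are invisible to BP. Encoding a relational structure in a graph follows Feder and Vardi~\cite{FV}, and the certification step adapts the uncoloring procedure of Alon and Kahale~\cite{AK}. The proof of (c) uses the duality method of Sohn and Wein~\cite{SoW}, with a certificate adapted to zero affinities, and a truncated exponential moment as in~\cite{KWB}.

Three questions are left open. We do not settle the optimality of message passing in the spiked Wigner model with Gaussian noise. We do not obtain polynomial time for a strictly positive $C$. And we do not refute the conjecture that weak recovery is hard below the Kesten--Stigum threshold: our model is above that threshold, because the roles can be estimated. What fails is the prediction for the best accuracy achievable in polynomial time.

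\section{Proof of Theorems~\ref{main} and~\ref{noisy}}

We prove both theorems together, allowing $0\le\nu\le1$. Let $\delta=\epsilon/50$. For an integer $m$ put
\[
\cR=\F_2^m\setminus\{0\},\qquad R=2^m-1,\qquad d=\lceil1000\,m/\delta\rceil ,
\]
and fix $m$ so large that
\begin{equation}\label{params}
3\sqrt{m/R}\le\delta/10,\qquad 40d\le R-1,\qquad 2^{-m}\le\epsilon/4 .
\end{equation}
A further constant $D$ will be chosen large at the end. The letter $K$ denotes constants that may depend on $\epsilon$ and $m$, but not on $D$, $\nu$ or $n$. We write $\ip{\cdot}{\cdot}$ for the standard bilinear form on $\F_2^m$.

\begin{lemma}\label{lem:b}
There is a symmetric function $b:\cR\times\cR\to\F_2$ such that for every map $h:\cR\to\F_2^m$,
\[
\Big|\avg_{r\ne s}\,(-1)^{\ip{s}{h(r)}+\ip{r}{h(s)}+b(r,s)}\Big|\le\delta/10 .
\]
\end{lemma}

The communities are the triples $(r,i,z)\in\cR\times\{1,2,3\}\times\F_2^m$, so $q=3R\,2^m$. We call $(r,i)$ the \emph{role}, $i$ the \emph{layer} and $z$ the \emph{value}. Two roles $(r,i)$ and $(r,j)$ with $i\ne j$ are \emph{partners}. The affinity between $(r,i,z)$ and $(s,j,z')$ is
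\begin{itemize}
\item $3RD$, if the roles are partners (\emph{heavy} edges);
\item $6Rd/(R-1)$, if $i=j$, $r\ne s$ and
\begin{equation}\label{eq}
\ip{s}{z}+\ip{r}{z'}=b(r,s)
\end{equation}
(\emph{light} edges);
\item $0$ in all other cases.
\end{itemize}
For each $z$, exactly half of the $z'$ satisfy~\eqref{eq}. Hence every community has expected degree $2D+d$ in the limit.

We write $\sigma_v=(r_v,i_v,z_v)$. The observed graph is $G=G_0\cup G_1$, where $G_0$ consists of the heavy and light edges, and $G_1$ is an independent graph of \emph{noise} edges with edge probability $1-e^{-\nu/n}$. By Chebyshev's inequality, w.h.p.\ every community has $(1+o(1))n/q$ vertices, $G_1$ has at most $\nu n$ edges, and
\begin{equation}\label{degrees}
\sum_v\deg(v)^2\le KD^2n,\qquad \sum_v\deg_{\rm light}(v)^2\le Kn .
\end{equation}

\subsection{The lower bounds}

Both bounds hold even if the estimator is told all the roles.

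\paragraph{Local estimators.}
Tell the estimator also whether each edge is heavy, light or noise. The labelled ball of radius $t$ converges in total variation to the first $t$ generations of a multitype Galton--Watson tree. In this tree a vertex $v$ has a Poisson$(d)$ number of light children $w$, with $r_w$ independent and uniform on $\cR\setminus\{r_v\}$, whatever $z_v$ is. The values of heavy and noise children are independent of $z_v$. So, given the tree and the roles, the values are uniform on the set of solutions of the light equations~\eqref{eq}.

It follows that $z_v$, given the data in the subtree of $v$, is uniform on an affine subspace. Let $L(v)$ be the space of all $a$ for which $\ip{a}{z_v}$ is determined by these data. Then $L(v)=\F_2^m$ if $v$ is revealed, and otherwise
\[
L(v)=\mathrm{span}\{r_w:\ w\text{ a light child of }v,\ r_v\in L(w)\}.
\]
Call the children in this set \emph{informative}. Let $p_t$ be the probability that $r\in L(v)$ for a subtree of depth $t$, where $r\in\cR\setminus\{r_v\}$. It does not depend on the pair $(r,r_v)$, because the recursion is equivariant under $GL_m(\F_2)$, which is transitive on such pairs.

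At depth $t+1$ the number $k$ of informative children is Poisson$(dp_t)$, and their span contains at most $2^k-1$ elements of $\cR$. Averaging over $r$ gives $p_0=\alpha$ and
\[
p_{t+1}\le\alpha+\frac{\E 2^k-1}{R-1}=\alpha+\frac{e^{dp_t}-1}{R-1}.
\]
Take $\alpha=\epsilon/(4+8d)$. If $p_t\le2\alpha$, then $dp_t\le1$, so $p_{t+1}\le\alpha+4\alpha d/(R-1)\le2\alpha$. Thus $p_t\le 2\alpha$ for all $t$, and the root has $L\ne\{0\}$ with probability at most $\alpha+2\alpha d=\epsilon/4$. When $L=\{0\}$ its value is uniform. Therefore
\[
\P\big(\pi(\widehat\sigma_v)=\sigma_v\big)\le2^{-m}+\epsilon/4+o(1)\le\epsilon/2+o(1)
\]
for each fixed $\pi\in S_q$. The balls around two given vertices are asymptotically independent, so the fraction of such $v$ concentrates. A union bound over $\pi$ proves (b).

\paragraph{Polynomials.}
For $a\in\cR$ let $\chi_a=(-1)^{\ip{a}{z_1+z_2}}$, and let $J$ be the indicator that vertices $1$ and $2$ have the same role.

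\begin{proposition}\label{prop:ld}
There is $c>0$, depending only on $\epsilon$ and $m$, such that for large $n$, every $a\in\cR$, and every polynomial $g$ in $A$ of degree at most $cn$ whose coefficients may depend on the roles,
\[
\big(\E[g\,J\chi_a]\big)^2\le\frac Kn\,\E g^2 .
\]
\end{proposition}

Write $\Theta=2^{-m}J+\Theta'$, where $\Theta'=2^{-m}J\sum_{a\in\cR}\chi_a$. Then $\E\Theta'^2=(1-2^{-m})/q$. Applying the proposition to $g=f-2^{-m}J$, we get
\[
\E(f-\Theta)^2=\E(g-\Theta')^2\ge\frac{1-2^{-m}}{q}-\frac Kn ,
\]
which proves (c).

\subsection{The upper bound}

The algorithm has a parameter $\kappa\ge0$, which will be zero when $\nu=0$.
\begin{enumerate}
\item Split the vertices into $3R$ clusters by the spectral method described in the proof of Proposition~\ref{prop:roles}. Declare two clusters partners if at least $Dn/(6R)$ edges join them. This groups the clusters into $R$ triples.
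\item As long as some vertex has fewer than $D/4$ surviving neighbors in one of the two partners of its cluster, delete it.
\item Try each of the $R!$ ways of naming the triples by the elements of $\cR$. For every surviving edge $uv$ between different triples, named $r$ and $s$ respectively, write the equation
\[
\ip{s}{y_u}+\ip{r}{y_v}=b(r,s)
\]
in unknowns $y_v\in\F_2^m$. Try each way of discarding at most $\kappa n$ of these equations, and solve the rest by Gaussian elimination. Stop at the first solution, set $y_v=0$ on deleted vertices, and return $\widehat\sigma_v=(\text{cluster of }v,\ y_v)$.
\end{enumerate}

The first two steps remove every error when there is no noise.

\begin{proposition}\label{prop:roles}
If $D$ is large, then w.h.p.\ the clusters can be identified with the roles so that the following hold. At most $Kn/D$ vertices are misplaced, the partner relation is the correct one, at most $Kn/D$ vertices are deleted, and at most $10\nu n/D$ misplaced vertices survive.
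\end{proposition}

Next, any approximate solution of the equations reveals the communities, even if the triples are wrongly named. For a permutation $\tau$ of $\cR$ and $y\in(\F_2^m)^n$, say that a pair $uv$ \emph{violates} $(\tau,y)$ if
\[
\ip{\tau r_v}{y_u}+\ip{\tau r_u}{y_v}\ne b(\tau r_u,\tau r_v).
\]

\begin{proposition}\label{prop:rigid}
W.h.p.\ the following holds for all $(\tau,y)$. If at most $\delta dn/200$ light edges violate $(\tau,y)$, then there is a set of at least $(1-\delta-o(1))n$ vertices in which any two vertices $u,u'$ with the same role satisfy $y_u=y_{u'}$ if and only if $z_u=z_{u'}$.
\end{proposition}

We now prove (a). Under the correct naming of the triples, $y=z$ satisfies every equation whose edge lies in $G_0$ and has no misplaced endpoint. By Proposition~\ref{prop:roles}, \eqref{degrees} and the Cauchy--Schwarz inequality, the other equations number at most
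\[
\nu n+\big(10\nu n/D\cdot KD^2n\big)^{1/2}\le K\sqrt{D\nu}\;n .
\]
We set $\kappa=K\sqrt{D\nu}$ with this value of $K$. Then step 3 finds a solution w.h.p.

Let $y$ be the solution found, and let $\tau$ be the permutation taking the correct naming to the one that was used. A light edge can violate $(\tau,y)$ only if it was discarded or touches a deleted or misplaced vertex. By~\eqref{degrees} there are at most $\kappa n+Kn/\sqrt D$ such edges. This is less than $\delta dn/200$ once $D$ is large and then $\nu$ is small.

So Proposition~\ref{prop:rigid} applies. On the correctly placed vertices of the set it provides, $\sigma_v\mapsto\widehat\sigma_v$ is a well-defined injective map. Hence $\agr(\widehat\sigma)\ge1-2\delta$ w.h.p.

To predict $\Theta$, permute the vertices at random beforehand, and output $1$ if vertices $1$ and $2$ lie in the same estimated class and this class has at most $2n/q$ elements. Larger classes contain at most $(4\delta+o(1))n$ vertices in total, since about half or more of their members are mislabelled. An error on a pair requires one of its vertices to be mislabelled or to lie in such a class, and each vertex is in at most $(3+o(1))n/q$ erroneous pairs. The mean squared error is therefore at most $(36\delta+o(1))/q\le\epsilon/q$.

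If $\nu=0$, then $\kappa=0$, and step 3 solves at most $R!$ linear systems, so the running time is polynomial. In general it is $\mathrm{poly}(n)\,e^{O(\kappa\log(1/\kappa))n}$, because $G$ has $O(n)$ edges w.h.p. This proves both theorems. It remains to prove the three propositions and the lemma.

\begin{proof}[Proof of Proposition~\ref{prop:ld}]
Condition on the roles and on the heavy and noise edges, and assume $J=1$. Let $\cE$ be the set of pairs $uv$ with $i_u=i_v$ and $r_u\ne r_v$. For $e\in\cE$ let $I_e$ indicate that the values satisfy~\eqref{eq} on $e$, and let $X_e$ indicate a light edge. Given the values, the $X_e$ are independent Bernoulli$(pI_e)$ variables, where $p=(1+o(1))\,6Rd/((R-1)n)$. The function $g$ is a polynomial of degree at most $k=\lfloor cn\rfloor$ in the $X_e$. For $F\subseteq\cE$ write $I_F$ and $X_F$ for the products over $F$.

\emph{A dual certificate.} Call $F$ consistent if $\P(I_F=1)>0$. Subsets of consistent sets are consistent. For consistent $F$ let
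\[
\varphi(F)=\E[\chi_a\mid I_F=1],\qquad v_F=\sum_{H\subseteq F}(-1)^{|F\setminus H|}\varphi(H),
\]
and let $v_F=0$ otherwise. Define
\[
U=\sum_{|F|\le k}v_F\prod_{e\in F}\frac{X_e-pI_e}{1-p}.
\]
Given the values, the expectation of $X_H$ times the product indexed by $F$ is $\indi\{F\subseteq H\}\,p^{|H|}I_H$. By M\"obius inversion, for $|H|\le k$,
\[
\E[X_HU]=p^{|H|}\,\P(I_H=1)\sum_{F\subseteq H}v_F=\E[X_H\chi_a].
\]
Thus $\E[g\chi_a]=\E[gU]$. The products in $U$ are orthogonal given the values, and $|v_F|\le2^{|F|}$. Hence
\begin{equation}\label{Unorm}
\E U^2\le\sum_{|F|\le k,\ v_F\ne0}w^{|F|},\qquad w:=\frac{4p}{1-p}.
\end{equation}
By the Cauchy--Schwarz inequality, it suffices to show that the right side has expectation at most $K/n$ over the roles of the vertices $3,\dots,n$.

\emph{The support of the certificate.} We have $\varphi(F)=0$ unless $\ip{a}{z_1+z_2}$ is a sum of linear forms of equations in $F$, and in that case $\varphi(F)=\pm1$ is determined by any such representation. So $v_F=0$ unless $F$ touches both $1$ and $2$.

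Suppose a vertex $u\ge3$ has degree one in $F$, or has degree two and its two neighbors have different roles. Then the equations at $u$ involve linearly independent forms in $z_u$, so they occur in no such representation. Adding one of these edges to a subset of $F$ does not change $\varphi$, and $v_F=0$. In summary, if $v_F\neq0$, then $F$ touches $1$ and $2$, and every other vertex of $F$ either has degree at least three or has exactly two neighbors, of equal role. Call such $F$ \emph{admissible}.

\emph{Counting admissible sets.} Let $\zeta$ be $8R$ times a centered Bernoulli variable of parameter $1/(64R^3)$. Then $\E\zeta=0$, $\E\zeta^2\le1/R$, and $\E\zeta^j\ge1$ for all $j\ge3$. For $u\ge3$ and $s\in\cR$ let $\xi_u(s)=\eta_u(s)+\zeta_u$, where the $\eta_u(s)$ are uniform signs, the $\zeta_u$ are copies of $\zeta$, and all are independent. Let $\xi_1=\xi_2=1$.

Every mixed moment of the coordinates of $\xi_u$ is nonnegative. It is at least one if it has order three or more, or is the square of a single coordinate. Put $\psi_{uv}=\xi_u(r_v)\xi_v(r_u)$. Then every product of the $\psi_e$, with repetitions allowed, has nonnegative mean, and $\prod_{e\in F}\psi_e$ has mean at least one if $F$ is admissible.

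Let $S_0$ be the sum of $w\psi_e$ over the pairs $e\in\cE$ that avoid $1$ and $2$, and let $S_1$ be the same sum over the pairs containing $1$. Since $J=1$, the pair $\{1,2\}$ is not in $\cE$, and the sum over the pairs containing $2$ also equals $S_1$. Expanding the powers shows that the right side of~\eqref{Unorm} is at most
\begin{equation}\label{gen}
\sum_{k_0\le k}\ \sum_{k_1,k_2\ge1}\frac{\E_\xi\big[S_0^{k_0}S_1^{k_1+k_2}\big]}{k_0!\,k_1!\,k_2!}
\le\E_\xi\Big[(e^{|S_1|}-1)^2\sum_{j\le k}\frac{|S_0|^j}{j!}\Big].
\end{equation}

Define a vector $Z$ of fixed dimension by
\[
Z_{r,i,s}=\sqrt{\frac{3R}{2n}}\ \sum_{u\ge3}\indi\{(r_u,i_u)=(r,i)\}\,\xi_u(s).
\]
With the roles now random, $Z$ is a normalized sum of i.i.d.\ bounded centered vectors. Its covariance is at most the identity, because that of $\xi_u$ is at most twice the identity. We have $|Z|\le K\sqrt n$, and by~\eqref{params}, for large $n$,
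\[
|S_0|\le\frac{wn}{3R}\,|Z|^2\le\frac{|Z|^2}{4},\qquad |S_1|\le\frac{K|Z|}{\sqrt n}\le K .
\]
So the mean of~\eqref{gen} is at most
\[
\frac Kn\,\E\Big[|Z|^2\sum_{j\le k}\frac{(|Z|^2/4)^j}{j!}\Big].
\]
Bernstein's inequality on a fixed net of directions gives $c_0>0$ such that $\P(|Z|\ge x)\le Ke^{-x^2/3}$ for $x\le c_0\sqrt n$. On the event $|Z|\le c_0\sqrt n$ we bound the sum by $e^{|Z|^2/4}$, and the contribution to the expectation is at most $K$. The complementary event contributes at most $Kn\,e^{-c_0^2n/3}(eK/c)^{cn}$, which tends to zero if $c$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:roles}]
\emph{Clustering.} We use the following concentration result~\cite{FO,LLV}. Consider a graph with independent edges of probabilities at most $\Delta/n$, where $\Delta$ is a large constant. Let $A'$ be its adjacency matrix after removing all edges at vertices of degree above $2\Delta$. Then $\|A'-\E A\|=O(\sqrt\Delta)$ w.h.p., with an absolute constant. We apply this given the labels, with $\Delta=3RD+1$.

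Let $M_{uv}=3RD/n$ if $u$ and $v$ have partner roles, and $M_{uv}=0$ otherwise. Bounding the norm by the row sums gives $\|\E A-M\|\le K$. Since $M$ has rank at most $3R$, the best rank-$3R$ approximation $\widehat A$ of $A'$ satisfies $\|\widehat A-M\|_F^2\le KD$.

Rows of $M$ with equal roles coincide, and rows with different roles are at distance at least $\rho:=D\sqrt{2R/n}$. Call a row of $\widehat A$ \emph{accurate} if it is within $\rho/10$ of the corresponding row of $M$. All but $Kn/D$ rows are accurate.

Repeat the following $3R$ times. Choose a row of $\widehat A$ whose ball of radius $\rho/5$ contains the most remaining rows, and remove the remaining rows within $2\rho/5$ of it as a cluster. The smaller ball contains at least $n/(4R)$ remaining rows, hence an accurate one. The cluster therefore contains all accurate rows of that role and no other accurate row. Leftover vertices are assigned arbitrarily. Thus at most $Kn/D$ vertices are misplaced.

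By~\eqref{degrees}, misplaced vertices touch at most $K\sqrt D\,n$ edges. Partner roles are joined by at least $(1-o(1))Dn/(3R)$ edges, and other pairs of roles by at most $Kn$. So for large $D$ the partner relation is found correctly.

\emph{Small sets are sparse.} There is $\theta>0$, depending only on $R$, such that w.h.p.
\begin{equation}\label{sparse}
\text{every set $S$ with $|S|\le\theta n$ spans at most $D|S|/40$ edges of $G_0$.}
\end{equation}
Indeed, the probability that this fails for some set of size $s$ is at most $(en/s)^s(60eRs/n)^{Ds/40}$. For $D\ge80$ and small $\theta$, the sum of these bounds over $s\le\theta n$ tends to zero.

\emph{Few vertices are deleted.} W.h.p.\ at most $n/D$ vertices have fewer than $D/2$ heavy neighbors in one of their partner roles. Let $B$ be a set of size $\lceil Kn/D\rceil$ containing these vertices and the misplaced ones. When a vertex outside $B$ is deleted, it has at least $D/4$ heavy edges to vertices that are in $B$ or were deleted earlier. If $|B|$ vertices outside $B$ were deleted, the first $|B|$ of them together with $B$ would form a set of size $2|B|$ spanning at least $D|B|/4$ edges of $G_0$. For large $D$ this contradicts~\eqref{sparse}.

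\emph{Survivors are certified.} Let $W$ be the set of misplaced survivors. Take $v\in W$, placed in the cluster $(r,i)$. We claim that some partner $(r,j)$ of $(r,i)$ has affinity zero with the true role of $v$. If $r_v=r$, take $j=i_v$, since there are no edges of $G_0$ within a role. If $r_v\ne r$, take $j\notin\{i,i_v\}$, since light edges stay within a layer.

Now $v$ has at least $D/4$ surviving neighbors in the cluster $(r,j)$. By the claim, each of them is in $W$ or is joined to $v$ by a noise edge. Summing over $v\in W$ and using~\eqref{sparse},
\[
\frac{D|W|}{4}\le\frac{D|W|}{20}+2\nu n ,
\]
that is, $|W|\le10\nu n/D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Condition on the labels. Fix $(\tau,y)$ and a layer $i$, and let $V_r$ be the set of vertices of role $(r,i)$. For $r\neq s$ define
\[
\omega_u(s)=(-1)^{\ip{s}{z_u}+\ip{\tau s}{y_u}}\quad(u\in V_r),\qquad \Phi_r(s)=\avg_{u\in V_r}\omega_u(s).
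\]
Call $u\in V_r$ \emph{good} if $\omega_u(s)$ differs from the sign of $\Phi_r(s)$ for less than a fifth of the $s\in\cR\setminus\{r\}$. (Take the sign of zero to be $+1$.)

If $u,u'\in V_r$ are good, then $\ip{s}{z_u+z_{u'}}$ and $\ip{\tau s}{y_u+y_{u'}}$ differ for less than two fifths of these $s$. A nonzero linear form equals one on at least $2^{m-1}-1$ of any $R-1$ elements of $\cR$, that is, on at least half of them. Therefore $z_u=z_{u'}$ if and only if $y_u=y_{u'}$. So it suffices to show that w.h.p.\ every $(\tau,y)$ for which, in some layer,
\begin{equation}\label{manybad}
\avg_r\ \frac{|\{u\in V_r\text{ not good}\}|}{|V_r|}\ge\delta
\end{equation}
is violated by more than $\delta dn/200$ light edges.

Assume~\eqref{manybad}. For $u\in V_r$ and $v\in V_s$ put
\[
\chi=(-1)^{\ip{s}{z_u}+\ip{r}{z_v}+b(r,s)},\qquad
\chi'=(-1)^{\ip{\tau s}{y_u}+\ip{\tau r}{y_v}+b(\tau r,\tau s)} .
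\]
Let a bar denote the average over $r\ne s$, $u\in V_r$ and $v\in V_s$. Choosing one uniform vertex from each $V_r$ exhibits $\overline\chi$ and $\overline{\chi'}$ as averages of the quantities in Lemma~\ref{lem:b}. Both are therefore at most $\delta/10$ in absolute value. Moreover,
\[
\overline{\chi\chi'}\le\avg_{r\ne s}|\Phi_r(s)\Phi_s(r)|\le\avg_{r\ne s}|\Phi_r(s)|\le1-\frac{2\delta}{5},
\]
because $1-|\Phi_r(s)|$ is twice the fraction of $u\in V_r$ for which $\omega_u(s)$ differs from the sign of $\Phi_r(s)$.

A pair can carry a light edge and violates $(\tau,y)$ exactly when $\chi=1$ and $\chi'=-1$. The density of such pairs is
\[
\frac14\,\overline{(1+\chi)(1-\chi')}\ge\frac14\Big(\frac{2\delta}5-\frac{\delta}{5}\Big)=\frac\delta{20}.
\]
The layer has $(1+o(1))(n/3R)^2R(R-1)/2$ pairs with distinct roles. So the number of violating light edges in it is binomial, with mean at least $(1-o(1))\delta dn/60$. By the Chernoff bound, it is at most $\delta dn/200$ with probability at most $e^{-\delta dn/560}$. There are $3\cdot R!\,2^{mn}$ choices of $(i,\tau,y)$, and $\delta d\ge1000m$. A union bound finishes the proof.
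\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:b}]
Choose $b(r,s)$ uniformly and independently for the $R(R-1)/2$ unordered pairs. For fixed $h$, Hoeffding's inequality shows that the average exceeds $3\sqrt{m/R}$ in absolute value with probability at most $2e^{-9m(R-1)/4}$. There are $2^{mR}$ maps $h$, so some $b$ works for all of them. Now use~\eqref{params}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AK} N. Alon and N. Kahale. A spectral technique for coloring random 3-colorable graphs. \emph{SIAM J. Comput.}, 1997.
\bibitem{BEHSWZ} A. Bandeira, A. El Alaoui, S. Hopkins, T. Schramm, A. Wein and I. Zadik. The Franz--Parisi criterion and computational trade-offs in high dimensional statistics. \emph{NeurIPS}, 2022.
\bibitem{BHJK} R.-D. Buhai, J.-T. Hsieh, A. Jain and P. Kothari. The quasi-polynomial low-degree conjecture is false. \emph{FOCS}, 2025.
\bibitem{CMSW} B. Chin, E. Mossel, Y. Sohn and A. Wein. Stochastic block models with many communities and the Kesten--Stigum bound. \emph{COLT}, 2025.
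\bibitem{DKMZ} A. Decelle, F. Krzakala, C. Moore and L. Zdeborov\'a. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. \emph{Phys. Rev. E}, 2011.
\bibitem{DK} I. Diakonikolas and D. Kane. Non-Gaussian component analysis via lattice basis reduction. \emph{COLT}, 2022.
\bibitem{EK} A. El Alaoui and F. Krzakala. Estimation in the spiked Wigner model: A short proof of the replica formula. \emph{ISIT}, 2018.
\bibitem{FV} T. Feder and M. Vardi. The computational structure of monotone monadic SNP and constraint satisfaction. \emph{SIAM J. Comput.}, 1998.
\bibitem{FO} U. Feige and E. Ofek. Spectral techniques applied to sparse random graphs. \emph{Random Structures Algorithms}, 2005.
\bibitem{FJSW} D. Fu, C. Jones, Y. Sohn and A. Wein. Degree-$o(n)$ optimality of approximate message passing. arXiv:2611.35830, 2026.
\bibitem{HN} P. Hell and J. Ne\v set\v ril. On the complexity of $H$-coloring. \emph{J. Combin. Theory Ser. B}, 1990.
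\bibitem{HW} J. Holmgren and A. Wein. Counterexamples to the low-degree conjecture. \emph{ITCS}, 2021.
\bibitem{HS} S. Hopkins and D. Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. \emph{FOCS}, 2017.
\bibitem{KMS} V. Kanade, E. Mossel and T. Schramm. Global and local information in clustering labeled block models. \emph{IEEE Trans. Inform. Theory}, 2016.
\bibitem{KWB} D. Kunisky, A. Wein and A. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv:1907.11636, 2019.
\bibitem{KY} D. Kunisky and X. Yu. Computational hardness of detecting graph lifts and certifying lift-monotone properties of random regular graphs. \emph{FOCS}, 2024.
\bibitem{LLV} C. Le, E. Levina and R. Vershynin. Concentration and regularization of random graphs. \emph{Random Structures Algorithms}, 2017.
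\bibitem{Li} Z. Li. Almost sharp equivalence between approximate message passing and low-degree polynomials. arXiv:2609.06988, 2026.
\bibitem{MW} A. Montanari and A. Wein. Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. \emph{Probab. Theory Related Fields}, 2025.
\bibitem{MNS} E. Mossel, J. Neeman and A. Sly. Belief propagation, robust reconstruction and optimal recovery of block models. \emph{Ann. Appl. Probab.}, 2016.
\bibitem{SchW} T. Schramm and A. Wein. Computational barriers to estimation from low-degree polynomials. \emph{Ann. Statist.}, 2022.
\bibitem{SoW} Y. Sohn and A. Wein. Sharp phase transitions in estimation with low-degree polynomials. \emph{STOC}, 2025.
\bibitem{TWZ} K. Tsirkas, L. Wang and I. Zadik. The monotonicity of the Franz--Parisi potential is equivalent with low-degree MMSE lower bounds. arXiv:2603.20070, 2026.
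\bibitem{YP} Q. Yu and Y. Polyanskiy. Ising model on locally tree-like graphs: uniqueness of solutions to cavity equations. \emph{IEEE Trans. Inform. Theory}, 2024.
\bibitem{ZSWB} I. Zadik, M. J. Song, A. Wein and J. Bruna. Lattice-based methods surpass sum-of-squares in clustering. \emph{COLT}, 2022.
\bibitem{ZK} L. Zdeborov\'a and F. Krzakala. Statistical physics of inference: thresholds and algorithms. \emph{Adv. Phys.}, 2016.
\end{thebibliography}

\end{document}
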